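\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}

\numberwithin{equation}{section}

\def\cA{{\mathcal A}}
\def\cH{{\mathcal H}}
\def\cR{{\mathcal R}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\gg{{\mathfrak g}}
\def\gn{{\mathfrak n}}
\def\gsl{{\mathfrak{sl}}}
\def\bra{\langle}
\def\ket{\rangle}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\pagestyle{plain}

\title{An effective Hilbert theorem for vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cV$ be a simple, nonnegatively graded vertex superalgebra which is strongly generated by a finite-dimensional module $X$ over a reductive group $G$ of automorphisms. We give an explicit strong generating set for $\cV^G$, of weight at most $2dr\beta(\beta+2r)$. Here $\beta$ is the classical degree bound for the invariants of arbitrarily many copies of $X$, $r$ is the largest dimension of an irreducible constituent of $X$, and $d$ bounds the weights of the generators and of fields dual to them. The bound has the optimal order of growth in each of $d$, $r$ and $\beta$. It implies the conjecture of Lian and Linshaw on the vertex algebra Hilbert problem. For universal affine vertex algebras, it gives a single finite set which strongly generates $V_k(\gg,B)^G$ at every level $k\neq 0$.
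\end{abstract}

\keywords{invariant theory; vertex algebra; reductive group action; orbifold construction; strong finite generation; degree bound; $\cW$-algebra}
\maketitle

\section{Introduction}

A vertex algebra $\cA$ is {\it strongly finitely generated} when it is spanned by the normally ordered monomials in finitely many fields and their derivatives. If $\cA$ is graded by weight, we write $b(\cA)$ for the least number $b$ such that the fields of weight at most $b$ strongly generate $\cA$. The {\it vertex algebra Hilbert problem} asks whether $b(\cV^G)$ is finite when $\cV$ is strongly finitely generated and $G$ is a reductive group of automorphisms. This fails for abelian vertex algebras, already for $G=\Z/2\Z$. Lian and Linshaw conjectured that it holds whenever $\cV$ is simple and $\mathbb{N}$-graded with finite-dimensional weight spaces \cite{LiL}.

After early examples such as \cite{BFH}\cite{DN}, the first general results were proved by Linshaw, for $\beta\gamma$- and $bc$-systems \cite{LI} and for Heisenberg algebras \cite{LII}\cite{LIII}. In \cite{LIII} he deduced by deformation that the invariant subalgebra $V_k(\gg,B)^G$ of a universal affine vertex algebra is strongly finitely generated for $k$ outside a countable set. Creutzig and Linshaw extended this method to all free field algebras, and to $\cW$-algebras and affine cosets at generic level \cite{CLI}\cite{CLII}. Recently Riesen proved the conjecture for {\it finite} groups, when the weight zero subspace is $\C$ \cite{R}.

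In classical invariant theory, finiteness is only the first question. To find the generators one needs to know where to stop looking, and this is the role of the degree bounds of Noether \cite{N}, Popov \cite{Po} and Derksen \cite{D}. The same need arises for vertex algebras, and \cite{LIII} ends with the problem of finding minimal strong generating sets. For groups of positive dimension, we know of no general bound on $b(\cV^G)$ in the literature. In this paper we prove such a bound, for all reductive groups.

Let $\cV$ be a vertex superalgebra, graded by $\frac12\Z_{\geq 0}$ with finite-dimensional weight spaces. We call $\cV$ {\it augmented} if its weight zero subspace is a local ring. This holds if that subspace is $\C$, and also if $\cV$ is simple. Let $G$ be a reductive algebraic group, not necessarily connected, acting rationally on $\cV$ by automorphisms which preserve weight and parity. Let $X$ be a finite-dimensional, graded, $G$-stable space of strong generators, contained in the kernel of the augmentation. Our bound depends on three numbers.
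\begin{itemize}
\item $\beta=\beta(G,X)$ is the least positive integer such that the ring $(\Sym\bigoplus_{j\geq 0}X_j)^G$, $X_j\cong X$, is generated in degree at most $\beta$. It is finite by theorems of Hilbert and Weyl.
\item $r$ is the largest dimension of an irreducible $G$-submodule of $X$.
\item $d\in\frac12\Z_{>0}$ is such that $X$ is {\it $d$-nondegenerate}. This means that $X$ lies in weight at most $d$, and each nonzero homogeneous element of $X$ has a nonzero two-point function with some field of weight at most $d$.
\end{itemize}
Such a $d$ exists whenever $\cV$ is simple. For a self-dual vertex operator algebra of CFT type it is just the largest weight occurring in $X$. Our main result is the following.

\begin{thm}\label{mainthm} Let $\cV$, $G$ and $X$ be as above, and suppose that $X$ is $d$-nondegenerate. Then
\begin{equation}\label{mainbound} b(\cV^G)\ \leq\ 2\,d\,r\,\beta\,(\beta+2r).\end{equation}
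More precisely, $\cV^G$ is strongly generated by the normally ordered polarizations of the classical invariants of degree at most $\beta$ whose weight is at most the right hand side of \eqref{mainbound}.
\end{thm}

This generating set does not depend on the operator product expansions of $\cV$, except through $d$. We may therefore regard Theorem \ref{mainthm} as a first fundamental theorem of invariant theory which holds for all such vertex algebras at once. The bound is linear in $d$, and quadratic in each of $r$ and $\beta$. We will see that none of these three exponents can be lowered, and that for cyclic orbifolds of rank one lattice vertex algebras, \eqref{mainbound} is asymptotically within a factor of $2$ of the truth. Forgetting the bound, we obtain the conjecture of \cite{LiL}, together with its extension to superalgebras.

\begin{cor}\label{conjcor} Let $\cV$ be a simple, strongly finitely generated vertex superalgebra, graded by $\frac12\Z_{\geq 0}$ with finite-dimensional weight spaces. Then $\cV^G$ is strongly finitely generated for every reductive group $G$ of automorphisms preserving weight and parity.
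\end{cor}

The proof of Theorem \ref{mainthm} has three steps. A strong generator of $\cV^G$ is detected by a linear functional $\varphi$ on $\cV$ which kills all decomposable invariants, and we study the correlation functions of $\varphi$. The first step is to show that these remain bounded when an invariant cluster of fields moves to infinity. It follows that a minimal nonzero correlation function is a polynomial $f$ in at most $\beta$ variables. The second step is to bound the degree of $f$ in each variable. We insert an auxiliary determinant of at most $r$ generators and as many dual fields. Cramer's rule writes the enlarged correlation function as a sum of at most $r$ terms, each of which is killed by an explicit differential operator with constant coefficients. Moving the determinant to infinity turns the product of these operators into a power of a single derivative, which kills $f$. The third step converts this into a bound on the weight of $\varphi$.

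Two ingredients of this argument have precedents. Differential equations for translations of invariant clusters, and the insertion of auxiliary pairs of fields, both appear in Riesen's proof for finite groups \cite{R}. There the auxiliary fields are indexed by the elements of $G$, and finiteness follows because a certain module over a polynomial ring is supported at the origin. This cannot work as it stands when $\dim G>0$. For a torus acting on the fields with charges $q_i$, the translation equations are solved by $(\sum_i q_iz_i)^w$ for every $w$. The idea that determinantal identities are responsible for finite generation is due to Linshaw \cite{LII}\cite{LIII}, who used them to construct decoupling relations in the Heisenberg orbifold $\cH(n)^{O(n)}$. That approach requires one to show that certain quantum corrections are nonzero. Here we apply the determinant to fields at distinct points, and the only quantity whose nonvanishing we need turns out to be a factorial.

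Simplicity of $\cV$ is not required in Theorem \ref{mainthm}, so it applies to universal affine vertex algebras at all nonzero levels, including the critical level. Let $\gg$ be an $n$-dimensional Lie algebra with a nondegenerate, symmetric, invariant bilinear form $B$, and let $G$ be a reductive group of automorphisms of $(\gg,B)$.

\begin{cor}\label{affcor} Let $\beta=\beta(G,\gg)$. There is a finite set $T$ of normally ordered polynomials, independent of $k$ and of weight at most $2n\beta(\beta+2n)$, which strongly generates $V_k(\gg,B)^G$ for every $k\neq 0$. Its structure constants can be chosen to be Laurent polynomials in $k$. The weights of a minimal strong generating set are the same for all but finitely many $k$.
\end{cor}

Thus the countable exceptional set in the main theorem of \cite{LIII} can be taken to be $\{0\}$, and the deformable $\cW$-algebra $\cW(\gg,B,G)_k$ of that paper can be chosen to exist and to equal $V_k(\gg,B)^G$ for all $k\neq 0$. The level $k=0$ must be excluded, as the case of abelian $\gg$ shows.

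We do not give a formula for a minimal strong generating set. Theorem \ref{mainthm} reduces this problem, in any given case, to a finite computation in linear algebra. We also do not know the optimal order of growth when $r$ and $\beta$ are both large. The examples in Section \ref{secsharp} would be consistent with a bound of order $d(r+\beta)^2$.

\section{Vertex algebras}

We work with vertex superalgebras over $\C$, and refer to \cite{FBZ}\cite{FHL}\cite{LL} for the basic theory. We write $a(z)=\sum_n a(n)z^{-n-1}$ for the field of $a\in\cV$, and $\partial$ for the translation operator. The Wick product is ${:}ab{:}=a(-1)b$, and iterated Wick products are nested to the right. We have $n!\,a(-n-1)=(\partial^na)(-1)$ for $n\geq 0$.

All our vertex algebras have a grading $\cV=\bigoplus_{w\in\frac12\Z_{\geq 0}}\cV[w]$ by finite-dimensional superspaces, with $1\in\cV[0]$ and
$$\wt(a(n)b)=\wt a+\wt b-n-1.$$
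{\it Homogeneous} will mean homogeneous for both weight and parity. Fields of weight zero have no singular operator products with each other. They generate an abelian vertex algebra, and $\cV[0]$ is a supercommutative algebra under the Wick product. If $\cV[0]$ is local, we say that $\cV$ is {\it augmented}. We then let $\epsilon:\cV\to\C$ be the linear map which sends $1$ to $1$ and kills both the radical of $\cV[0]$ and all elements of positive weight. Set $\cV_+=\ker\epsilon$. Then
\begin{equation}\label{aug}\epsilon({:}ab{:})=\epsilon(a)\epsilon(b),\qquad \partial\cV\subset\cV_+.\end{equation}
The reader may wish to assume that $\cV[0]=\C$, in which case $\cV_+=\bigoplus_{w>0}\cV[w]$.

For homogeneous $a,b$ with $h=\wt a+\wt b$, define the {\it two-point pairing}
$$\bra a,b\ket=\epsilon\big(a(h-1)b\big),$$
which is understood to be zero if $h\notin\Z$. Since $a(n)b=0$ for $n>h-1$, skew-symmetry gives $\bra b,a\ket=\pm\bra a,b\ket$. A graded subspace $X\subset\cV_+$ is {\it $d$-nondegenerate} if it lies in weight at most $d$, and for each nonzero homogeneous $a\in X$ there is a homogeneous $b\in\cV$ of weight at most $d$ with $\bra a,b\ket\neq 0$.

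\begin{lemma}\label{nondeg} \begin{enumerate}
\item If $\cV$ is simple, then $\cV$ is augmented, and every finite-dimensional graded subspace of $\cV_+$ is $d$-nondegenerate for some $d$.
\item If $\cV$ is a vertex operator algebra with $\cV[0]=\C$ and a nondegenerate invariant bilinear form, then every graded subspace of $\cV_+$ lying in weight at most $d$ is $d$-nondegenerate.
\end{enumerate}
\end{lemma}

\begin{proof} (1) An idempotent in a commutative differential algebra is constant, so an even idempotent $e\in\cV[0]$ satisfies $\partial e=0$. Then $e(z)=e(-1)$ is a projection commuting with $\partial$ and with all modes, and its image is an ideal. Hence $e=0$ or $e=1$, and the finite-dimensional algebra $\cV[0]$ is local.

Let $a\neq 0$ be homogeneous. The span of the elements $b(n)a$ is stable under all modes (Proposition 4.5.6 of \cite{LL}), so the elements $\partial^j(b(n)a)$ span an ideal. This ideal contains $1$. By \eqref{aug}, $\epsilon(b(n)a)\neq0$ for some $n$ and some homogeneous $b$, and so $\bra a,b\ket\neq 0$. On a finite-dimensional space, finitely many such $b$ suffice.

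(2) Normalize the invariant form by $(1,1)=1$. For $a,b\in\cV[w]$, invariance gives $(b,a)=(-1)^w\sum_{j\geq 0}\frac{1}{j!}\bra L_1^jb,a\ket$. If $a\neq 0$, the left side is nonzero for some $b$, so $a$ pairs nontrivially with some $L_1^jb$.
\end{proof}

For an augmented vertex algebra $\cA$, let $C_1(\cA)$ be the span of $\partial\cA$ and the elements ${:}uv{:}$ with $u,v\in\cA_+$. The following criterion is standard (see \cite{Li}); we include a proof since we allow $\cA[0]\neq\C$.

\begin{lemma}\label{nakayama} If $T\subset\cA_+$ is a set of homogeneous elements which spans $\cA_+/C_1(\cA)$, then $T$ strongly generates $\cA$.
\end{lemma}

\begin{proof} Let $C_2(\cA)$ be the span of the elements $u(-n)v$ with $n\geq 2$, and let $\gn$ be the image of $\cA_+$ in Zhu's supercommutative algebra $\cA/C_2(\cA)$. Then $\gn/\gn^2=\cA_+/C_1(\cA)$. In each fixed weight $\gn^k$ vanishes for large $k$, because $\gn[0]$ is nilpotent. Hence $T$ generates $\cA/C_2(\cA)$.

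Let $\cA'$ be the span of the normally ordered monomials in the elements of $T$ and their derivatives, and suppose that $\cA'$ contains everything of weight less than $w$. It remains to show that $\cA'$ contains each element $u(-n)v$ of weight $w$ with $n\geq 2$. Here $\wt u<w$, so we may assume that $u$ is a monomial, and we use induction on its length. The case $u=1$ is trivial. For $t\in T$ and $k\geq 1$, we have
\begin{multline*}(t(-k)u)(-n)v\\ =\sum_{j\geq 0}\binom{k+j-1}{j}\Big(t(-k-j)u(j-n)v\pm u(-k-n-j)t(j)v\Big).\end{multline*}
The elements $u(-k-n-j)t(j)v$ and $u(-n)v$ lie in $\cA'$, by the induction on length or because they have weight less than $w$. For $j>0$, the element $u(j-n)v$ has weight less than $w$. Since $\cA'$ is stable under $t(-k-j)$, the right side lies in $\cA'$.
\end{proof}

From now on, $\cV$ is augmented, $G$ is a reductive group acting as in the introduction, and $X\subset\cV_+$ is a finite-dimensional, $G$-stable, $d$-nondegenerate space of strong generators. We set $\cU=\cV^G$. Fix a decomposition of $X$ into irreducible $G$-submodules, each of which has a single weight and a single parity. We call these the {\it constituents} of $X$.

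\section{Some classical invariant theory}

In this section we ignore parity, and all tensor products are ordinary ones. For a finite-dimensional $G$-module $W$, let $\beta(G,W)$ be the least positive integer such that $(\Sym\bigoplus_{j\geq0}W_j)^G$, $W_j\cong W$, is generated in degree at most $\beta(G,W)$. By Theorem 2.5A of \cite{W}, this ring is generated by the polarizations of the invariants of $\dim W$ copies of $W$. Hilbert's theorem then shows that $\beta(G,W)$ is finite. We use it in the following form.

\begin{lemma}\label{split} Let $E_1,\dots,E_m$ be submodules of $W$, where $m>\beta(G,W)$. Then $(E_1\otimes\cdots\otimes E_m)^G$ is spanned by tensors $\tau'\otimes\tau''$, where $\tau'$ and $\tau''$ are invariant tensors occupying complementary, nonempty sets of positions.
\end{lemma}

\begin{proof} Identify $W^{\otimes m}$ with the part of $\Sym\bigoplus_jW_j$ which is linear in each of $W_1,\dots,W_m$. An invariant of degree $m$ is a sum of products of two invariants of positive degree. Take multihomogeneous components, and then apply equivariant projections $W\to E_i$.
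\end{proof}

Next we recall Cramer's rule. Let $E$ be a $G$-module of dimension $\rho$ with basis $e_1,\dots,e_\rho$, and let $e^1,\dots,e^\rho$ be the dual basis of $E'\cong E^*$. We have invariant tensors
$$\omega=\sum_{i=1}^\rho e_i\otimes e^i,\qquad D=\sum_{\pi,\pi'\in S_\rho}\sgn(\pi\pi')\ e_{\pi(1)}\otimes\cdots\otimes e_{\pi(\rho)}\otimes e^{\pi'(1)}\otimes\cdots\otimes e^{\pi'(\rho)}.$$
Label the factors of $E^{\otimes(\rho+1)}\otimes E'^{\otimes\rho}$ by the symbols $x_0,x_1,\dots,x_\rho,y_1,\dots,y_\rho$.

\begin{lemma}\label{cramer} For every $a\in E$ we have $a\otimes D=\sum_{j=1}^\rho\theta_j$, where $\theta_j$ is the tensor product of $\omega$, placed in the positions $(x_0,y_j)$, with a tensor in the remaining positions.
\end{lemma}

\begin{proof} For a permutation $\pi$ of $\{0,\dots,\rho\}$, let $\theta^\pi$ be the tensor with $a$ in position $x_{\pi(0)}$, and with $\omega$ in the positions $(x_{\pi(j)},y_j)$ for $j=1,\dots,\rho$. Since $\Lambda^{\rho+1}E=0$, we have $\sum_\pi\sgn(\pi)\theta^\pi=0$. The terms with $\pi(0)=0$ add up to $a\otimes D$. Take $-\theta_j$ to be the sum of the terms with $\pi(j)=0$.
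\end{proof}

\section{Correlation functions}

Let $\varphi$ be a linear functional on $\cV$ of weight $w$, that is, one which vanishes on $\cV[w']$ for $w'\neq w$. For $\tau=a_1\otimes\cdots\otimes a_m$, write $\tau(z)=a_1(z_1)\cdots a_m(z_m)1$, and extend this notation linearly. We need three standard consequences of the axioms; see Chapter 3 of \cite{FHL} or Section 4.5 of \cite{FBZ}.

\begin{enumerate}[(C1)]
\item For homogeneous $a_i$, the series $\varphi(\tau(z))$ is the expansion in $|z_1|>\cdots>|z_m|$ of a rational function $F_\varphi(\tau;z)$, which is homogeneous of degree $w-\sum_i\wt a_i$. Its only poles are on the diagonals $z_i=z_j$, where they have order at most $\wt a_i+\wt a_j$. Permuting the pairs $(a_i,z_i)$ changes it by the usual sign, which depends only on the parities.
\item The Laurent expansion of $F_\varphi(\tau;z)$ along $z_1=z_2$ is
$$\sum_n (z_1-z_2)^{-n-1}F_\varphi\big(a_1(n)a_2\otimes a_3\otimes\cdots\otimes a_m;z_2,\dots,z_m\big).$$
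\item Let $A=\tau'(x)$ and $A'=\tau''(y)$, regarded as series with coefficients in $\cV$. Let $x+t$ denote the result of adding $t$ to each $x_i$. Then the expansion of $F_\varphi(\tau'\otimes\tau'';x+t,y)$ at $t=\infty$ is $\sum_n\varphi(A(n)A')\,t^{-n-1}$. Here the coefficient of each power of $t$ is expanded in $|x_1|>|x_2|>\cdots$ and $|y_1|>|y_2|>\cdots$.
\end{enumerate}

Every tensor we use will lie in a product of spaces, each of which has a single parity. Reordering the fields therefore only introduces an overall sign. Taking $\varphi=\epsilon$ gives the vacuum correlation functions $F_\epsilon$. By \eqref{aug}, $\epsilon(a(n)v)=0$ for $a\in\cV_+$ and $n<0$, so
\begin{equation}\label{vacdecay} F_\epsilon(a_1\otimes\cdots\otimes a_m;z)=O(z_1^{-1})\quad\text{as } z_1\to\infty,\qquad\text{if }a_1\in\cV_+.\end{equation}

We call $\varphi$ {\it primitive} if it vanishes on $1$, on $\partial\cU$, and on ${:}uv{:}$ for all $u\in\cU_+$ and $v\in\cV_+$. The next lemma is a refinement of the partial translation equations in Section 3 of \cite{R}, in which we keep track of the limit.

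\begin{lemma}\label{cluster} Let $\varphi$ be primitive, let $\tau'$ be a $G$-invariant tensor, and let $\tau''$ be any tensor. As $t\to\infty$,
$$F_\varphi(\tau'\otimes\tau'';x+t,y)=F_\epsilon(\tau';x)F_\varphi(\tau'';y)+F_\varphi(\tau';x)F_\epsilon(\tau'';y)+O(t^{-1}).$$
\end{lemma}

\begin{proof} In the notation of (C3), write $A=\epsilon(A)1+A_+$ and $A'=\epsilon(A')1+A'_+$. The coefficients of $A_+$ lie in $\cU_+$ because $\tau'$ is invariant. The nonnegative powers of $t$ in (C3) add up to
$$\epsilon(A)\varphi(A')+\sum_{j\geq 0}\frac{t^j}{j!}\Big(\varphi\big({:}(\partial^jA_+)A'_+{:}\big)+\varphi(\partial^jA_+)\,\epsilon(A')\Big).$$
Since $\varphi$ is primitive, this equals $\epsilon(A)\varphi(A')+\varphi(A)\epsilon(A')$.
\end{proof}

Now let $\varphi$ be primitive and nonzero. Since $X$ strongly generates $\cV$ and $\varphi(1)=0$, there are constituents $E_1,\dots,E_m$ of $X$, with $m\geq 1$ and repetitions allowed, such that $F_\varphi$ is not identically zero on $E_1\otimes\cdots\otimes E_m$. Choose them so that $\mu=\sum_i\wt E_i$ is as small as possible, and subject to this, so that $m$ is as small as possible. Let $f$ be the restriction of $F_\varphi$ to $E_1\otimes\cdots\otimes E_m$. We call $f$ a {\it minimal correlation function} of $\varphi$, and $m$ its {\it length}.

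\begin{lemma}\label{minimal} For each $\tau\in E_1\otimes\cdots\otimes E_m$, the function $f(\tau;z)$ is a polynomial in $z$. It vanishes if $\tau=\tau'\otimes\tau''$, where $\tau'$ and $\tau''$ occupy complementary, nonempty sets of positions and $\tau'$ is $G$-invariant.
\end{lemma}

\begin{proof} By (C1) and (C2), to prove the first claim it suffices to show that
$$F_\varphi(v\otimes a_3\otimes\cdots\otimes a_m)=0,\qquad v=a_1(n)a_2,\quad n\geq 0,\quad a_i\in E_i.$$
The element $v$ is a linear combination of monomials $c_1(-n_1)\cdots c_l(-n_l)1$ with $n_i\geq1$, where each $c_i$ lies in a constituent of $X$ and
$$\sum_i\wt c_i\leq\wt v<\wt E_1+\wt E_2.$$
The function $F_\varphi(c_1\otimes\cdots\otimes c_l\otimes a_3\otimes\cdots\otimes a_m)$ vanishes by the minimality of $\mu$. Apply (C3) to it with $\tau'=c_1\otimes\cdots\otimes c_l$, and extract the coefficient of $\prod_ix_i^{n_i-1}$. This gives the required vanishing for each monomial.

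For the second claim, $F_\varphi(\tau')$ and $F_\varphi(\tau'')$ both vanish by minimality. By Lemma \ref{cluster}, the polynomial $f(\tau'\otimes\tau'';x+t,y)$ is $O(t^{-1})$. It is therefore zero.
\end{proof}

\section{A bound on the number of derivatives}

In this section we prove the estimate on which everything else rests. For $m\geq 1$, define
\begin{equation}\label{defK} K_m=r\big(4d(m+2r-2)+1\big)-1.\end{equation}

\begin{thm}\label{derivbound} Let $f$ be a minimal correlation function, of length $m$, of a nonzero primitive functional $\varphi$. Then $f(\tau;z)$ has degree at most $K_m$ in each variable $z_i$.
\end{thm}

By symmetry it is enough to treat $z_1$. Let $E=E_1$ and $\rho=\dim E\leq r$. Since $X$ is $d$-nondegenerate, $E$ pairs nontrivially with a homogeneous component of $\cV$ of weight at most $d$, having the same parity as $E$. The pairing gives a nonzero $G$-map from this component to $E^*$. It is surjective because $E$ is irreducible, and it splits because $G$ is reductive. We obtain a homogeneous submodule $E'\subset\cV$ of weight at most $d$, such that $\bra\ ,\ \ket$ is a perfect pairing between $E$ and $E'$. Define $\omega$ and $D$ as in Section 3, using dual bases for this pairing.

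\begin{lemma}\label{nonzero} The function $F_\epsilon(D;x_1,\dots,x_\rho,y_1,\dots,y_\rho)$ is not identically zero.
\end{lemma}

\begin{proof} Let $h=\wt E+\wt E'$, which is an integer. Let $v_j\in E$ and $v'_j\in E'$. Multiply $F_\epsilon(v_1\otimes\cdots\otimes v_\rho\otimes v'_1\otimes\cdots\otimes v'_\rho;x,y)$ by $\prod_j(x_j-y_j)^h$, and set $x_j=y_j$ for all $j$. By (C2), the result is, up to a fixed sign, the vacuum correlation function of the weight zero elements $v_j(h-1)v'_j$. By (C1) and \eqref{aug}, this is the constant $\prod_j\bra v_j,v'_j\ket$. Applying this to the terms of $D$, only those with $\pi=\pi'$ contribute, and we obtain $\pm\rho!$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{derivbound}] We may assume that $\tau=a\otimes\sigma$, where $a\in E$ and $\sigma\in E_2\otimes\cdots\otimes E_m$. We use the $m+2\rho$ variables
$$z_1,\dots,z_m,\qquad x_1,\dots,x_\rho,\qquad y_1,\dots,y_\rho,$$
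and we put $x_0=z_1$. For a list of variables, let $\delta$ denote the product of the $2d$-th powers of their pairwise differences. Define
$$P(z,x,y)=\delta(z,x,y)\,F_\varphi(a\otimes D\otimes\sigma;z_1,x,y,z_2,\dots,z_m).$$
All the fields have weight at most $d$, so $P$ is a polynomial by (C1).

By Lemma \ref{cramer} we have $P=\sum_{j=1}^\rho P_j$, where the polynomial $P_j$ is obtained by replacing $a\otimes D$ with $\theta_j$. Add $t$ to both $z_1$ and $y_j$, keeping all other variables fixed. Since $\theta_j$ contains the invariant tensor $\omega$ in these two positions, Lemma \ref{cluster} shows that $F_\varphi(\theta_j\otimes\sigma)$ stays bounded as $t\to\infty$. The factor $\delta(z,x,y)$ has degree $4d(m+2\rho-2)$ in $t$. Setting $N=4d(m+2\rho-2)+1$, we conclude that $(\partial_{z_1}+\partial_{y_j})^NP_j=0$. These operators commute, so
\begin{equation}\label{xi} \Xi P=0,\qquad\text{where}\quad \Xi=\prod_{j=1}^\rho(\partial_{z_1}+\partial_{y_j})^N.\end{equation}

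Next, add $t$ to all of the variables $x_1,\dots,x_\rho,y_1,\dots,y_\rho$. We have
$$\delta(z,x+t,y+t)=\pm\,\delta(z)\,\delta(x,y)\,t^{4d\rho m}\big(1+O(t^{-1})\big).$$
The tensor $D$ is invariant and even. By Lemma \ref{cluster}, the coefficient of $t^{4d\rho m}$ in $P(z,x+t,y+t)$ is $\pm(g\,p+g'q)$, where
$$\begin{aligned} g&=\delta(x,y)F_\epsilon(D;x,y),&\qquad p&=\delta(z)f(\tau;z),\\ g'&=\delta(x,y)F_\varphi(D;x,y),&\qquad q&=\delta(z)F_\epsilon(\tau;z).\end{aligned}$$
These are all polynomials. Since $\Xi$ commutes with translations, \eqref{xi} gives
\begin{equation}\label{xii} \Xi(g\,p)=-\Xi(g'q).\end{equation}

The polynomial $\delta(z)$ has degree $2d(m-1)$ in $z_1$. By \eqref{vacdecay}, $q$ has smaller degree in $z_1$, and hence so does the right side of \eqref{xii}. On the other hand, $g$ is homogeneous, and it is nonzero by Lemma \ref{nonzero}. Every term of $\Xi$ other than $\partial_{z_1}^{\rho N}$ lowers the degree in $(x,y)$. So the component of $\Xi(g\,p)$ whose degree in $(x,y)$ equals $\deg g$ is
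$$g\cdot\partial_{z_1}^{\rho N}p.$$
If $f(\tau;z)$ had degree at least $\rho N$ in $z_1$, this component would be nonzero and would have degree at least $2d(m-1)$ in $z_1$, contradicting \eqref{xii}. Hence $f(\tau;z)$ has degree at most $\rho N-1\leq K_m$ in $z_1$.
\end{proof}

\section{Strong generators of $\cV^G$}

Let $E_1,\dots,E_m$ be constituents of $X$, and let $\mathbf{k}=(k_1,\dots,k_m)$ be a list of nonnegative integers. Define a linear map $\tau\mapsto\tau_{\mathbf k}$ from $E_1\otimes\cdots\otimes E_m$ to $\cV_+$ by
$$(a_1\otimes\cdots\otimes a_m)_{\mathbf k}={:}\partial^{k_1}a_1\cdots\partial^{k_m}a_m{:}.$$
This map is $G$-equivariant. When $\tau$ is invariant, $\tau_{\mathbf k}$ lies in $\cU_+$, and we call it a {\it normally ordered polarization} of $\tau$. Let $T$ be the finite set of all $\tau_{\mathbf k}$ such that
\begin{equation}\label{defT} 1\leq m\leq\beta,\qquad k_1+\cdots+k_m\leq\tfrac12\,mK_m,\end{equation}
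where $E_1,\dots,E_m$ run over the constituents of $X$, and $\tau$ runs over a basis of $(E_1\otimes\cdots\otimes E_m)^G$.

\begin{thm}\label{explicit} The set $T$ strongly generates $\cV^G$.
\end{thm}

\begin{proof} By Lemma \ref{nakayama}, it suffices to show that $T$ spans $\cU_+/C_1(\cU)$. If it does not, there is a nonzero functional on $\cU$, of some weight $w$, which kills $1$, $C_1(\cU)$ and $T$. Let $\varphi$ be its composition with the $G$-invariant projection $\cR:\cV\to\cU$. This projection commutes with $\partial$ and with the modes of $\cU$, and it maps $\cV_+$ to $\cU_+$. Hence $\varphi$ is primitive and $G$-invariant, and it vanishes on $\partial\cV$.

Let $f$ be a minimal correlation function of $\varphi$, defined on $E_1\otimes\cdots\otimes E_m$. Since $\varphi$ is invariant, $f(\tau;z)\neq 0$ for some invariant tensor $\tau$, which we may take from our chosen basis. By Lemmas \ref{split} and \ref{minimal}, we have $m\leq\beta$.

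The polynomial $f(\tau;z)$ is homogeneous, and it has degree at most $K_m$ in each variable by Theorem \ref{derivbound}. It is killed by $\sum_i\partial_{z_i}$ because $\varphi(\partial\cV)=0$. The polynomials of degree at most $K_m$ in one variable $z$ form an irreducible $\gsl_2$-module, in which $\partial_z$ is the lowering operator and $z^j$ has weight $2j-K_m$. So $f(\tau;z)$ is a lowest weight vector in the $m$-th tensor power of this module. Such a vector has nonpositive weight, which means that $\deg f(\tau;z)\leq\frac12mK_m$.

Choose a monomial $z_1^{k_1}\cdots z_m^{k_m}$ which occurs in $f(\tau;z)$. Its coefficient is $\varphi(\tau_{\mathbf k})/k_1!\cdots k_m!$. Thus $\varphi(\tau_{\mathbf k})\neq 0$ for an element $\tau_{\mathbf k}\in T$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}] An element of $T$ has weight at most $md+\frac12mK_m$ for some $m\leq\beta$. Since $d\geq\frac12$ and $r\geq 1$,
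$$d+\tfrac12K_m=2dr(m+2r)-4dr+d+\tfrac12(r-1)\leq 2dr(m+2r).$$
The claim now follows from Theorem \ref{explicit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conjcor}] By Lemma \ref{nondeg}, $\cV$ is augmented. For large $w_0$, the space $X=\cV_+\cap\bigoplus_{w\leq w_0}\cV[w]$ is $G$-stable and strongly generates $\cV$. By the same lemma it is $d$-nondegenerate for some $d$, so Theorem \ref{mainthm} applies.
\end{proof}

Any classical estimate for $\beta$ now gives an estimate for $b(\cV^G)$. We record three.
\begin{enumerate}
\item If $G$ is finite, then $\beta\leq|G|$ by Noether's theorem \cite{N}, and $r^2\leq|G|$. Hence $b(\cV^G)\leq 6d\,|G|^{5/2}$. If $G$ is also abelian, then $r=1$ and $b(\cV^G)\leq2d\,|G|(|G|+2)$.
\item Fix $G$ and a set of generators for its coordinate ring. Suppose that $G$ acts on $X$ with finite kernel, by matrices whose entries have degree at most $A$ in these generators, where $A\geq 1$. Derksen's theorem \cite{D}, applied to $\dim X$ copies of $X$, gives $\beta\leq c_G(\dim X)^2A^{2\dim G}$ for a constant $c_G$. So for a fixed group, $b(\cV^G)$ is bounded by a polynomial in $d$, $\dim X$ and $A$.
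\item If $G=PGL_N$ and $X$ is a sum of adjoint and trivial representations, then $\beta\leq N^2$ by the theorem of Procesi and Razmyslov \cite{Pr}\cite{Ra}. Hence $b(\cV^G)\leq 6dN^6$.
\end{enumerate}

The same argument controls the $\cV^G$-modules occurring in $\cV$. For an irreducible $G$-module $L$, let $\cV^L$ denote the $L$-isotypic component of $\cV$.

\begin{thm} Suppose that $\cV[0]=\C$. Let $L$ be a nontrivial irreducible $G$-module, and set $\beta_L=\beta(G,X\oplus L^*)$. Then $\cV^L$ is spanned by the elements ${:}u_1\cdots u_lv{:}$ with $l\geq 0$, $u_i\in\cU_+$, and $v\in\cV^L$ of weight at most $4dr\beta_L(\beta_L+2r)$. In particular, $\cV^L$ is a $C_1$-cofinite $\cV^G$-module.
\end{thm}

\begin{proof} Let $\varphi$ be a nonzero functional on $\cV^L$ of weight $w$, which kills ${:}uv{:}$ for all $u\in\cU_+$ and $v\in\cV^L$. By induction on weight, it suffices to show that $w\leq4dr\beta_L(\beta_L+2r)$. Extend $\varphi$ by zero to the other isotypic components. Then $\varphi$ is primitive, and a minimal correlation function $f$ of $\varphi$ is nonzero on the $L$-isotypic part of $E_1\otimes\cdots\otimes E_m$.

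This isotypic part is spanned by the contractions of elements of $(E_1\otimes\cdots\otimes E_m\otimes L^*)^G$ with vectors in $L$. If $m\geq\beta_L$, Lemma \ref{split} writes these invariants as sums of products of two invariant tensors. The factor which does not involve $L^*$ cannot occupy all of the first $m$ positions, since $(L^*)^G=0$. Then Lemma \ref{minimal} shows that $f$ vanishes on the isotypic part, which is a contradiction. So $m<\beta_L$, and Theorem \ref{derivbound} gives $w\leq md+mK_m\leq 4drm(m+2r)$.
\end{proof}

\section{Invariant subalgebras of affine vertex algebras}

Let $\gg$, $B$ and $G$ be as in Corollary \ref{affcor}. The universal affine vertex algebra $V_k(\gg,B)$ is freely generated by a copy $X=\{X^\xi|\ \xi\in\gg\}$ of $\gg$ in weight one, with
$$X^{\xi}(z)X^{\eta}(w)\sim kB(\xi,\eta)(z-w)^{-2}+X^{[\xi,\eta]}(w)(z-w)^{-1}.$$
Thus $\bra X^\xi,X^\eta\ket=kB(\xi,\eta)$, and $X$ is $1$-nondegenerate whenever $k\neq 0$.

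\begin{proof}[Proof of Corollary \ref{affcor}] The set $T$ of Theorem \ref{explicit} is given by formulas which do not involve $k$. Since $d=1$ and $r\leq n$, the first claim follows.

Now regard $k$ as an indeterminate, and let $\mathbb{V}$ be the resulting vertex algebra over $\C[k]$. Each $\mathbb{V}^G[w]$ is a free $\C[k]$-module of finite rank. Since $G$ is reductive, its fiber at any level is the weight $w$ subspace of the invariant subalgebra at that level. Consider the quotient of $\mathbb{V}^G[w]$ by the $\C[k]$-span of the normally ordered monomials in the elements of $T$ and their derivatives. This is a finitely generated $\C[k]$-module whose fiber vanishes at each nonzero level, so it is killed by a power of $k$. Therefore every element of $\mathbb{V}^G$, and in particular every coefficient in the operator product of two elements of $T$, is a normally ordered polynomial in $T$ with coefficients in $\C[k,k^{-1}]$.

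Finally, for $w>0$ let $Q[w]$ be the quotient of $\mathbb{V}^G[w]$ by the derivatives and by the Wick products of invariants of positive weight. By Lemma \ref{nakayama}, the number of generators of weight $w$ in a minimal strong generating set for $V_k(\gg,B)^G$ is the dimension of the fiber of $Q[w]$ at $k$. For $k\neq 0$, this vanishes when $w>2n\beta(\beta+2n)$. The remaining $Q[w]$ are finitely many finitely generated $\C[k]$-modules, so their fiber dimensions are constant outside a finite set.
\end{proof}

The proof shows that the minimal strong generating type at every nonzero level, including the levels where it jumps, can be read off from the elementary divisors of finitely many explicit matrices over $\C[k]$. Since taking invariants is exact, the image of $T$ also strongly generates the invariant subalgebra of any $G$-equivariant quotient of $V_k(\gg,B)$, such as the simple quotient. For example,
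$$b\big(V_k(\gsl_N)^{SL(N)}\big)\leq 6N^6\qquad\text{for all }k\neq 0.$$

\section{Sharpness of the bound}\label{secsharp}

Some dependence on classical invariant theory is unavoidable. Zhu's commutative algebra of $V_k(\gg,B)$ is $\Sym(\gg)$, and a strong generating set for $V_k(\gg,B)^G$ maps onto a generating set for $\Sym(\gg)^G$. Hence $b(V_k(\gg,B)^G)$ is at least the largest degree of a minimal generator of $\Sym(\gg)^G$. The following examples show that the exponents in \eqref{mainbound} are the right ones.

\begin{thm} \begin{enumerate}
\item For all integers $d\geq 1$ and $N\geq 2$, there is an example with $r=1$ and $\beta=N$ in which
$$dN^2\leq b(\cV^G)\leq 2dN(N+2).$$
\item For all $n\geq 1$, there is an example with $d=1$, $\beta=2$ and $r=n$ in which
$$n^2+3n\leq b(\cV^G)\leq 8n(n+1).$$
\end{enumerate}
\end{thm}

\begin{proof} In both cases the upper bound is \eqref{mainbound}.

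(1) Let $\cV$ be the vertex algebra of the lattice $\Z\alpha$ with $(\alpha,\alpha)=2d$. It is strongly generated by the $d$-nondegenerate space $X$ spanned by the current $\alpha$ and the fields $e^{\pm\alpha}$ of weight $d$. Let the group $G$ of $N$-th roots of unity act on the charge $j\alpha$ sector by $\zeta^j$. Then $r=1$ and $\beta=N$, and $\cV^G$ is the vertex algebra of $\Z N\alpha$. Its elements of weight less than $dN^2$ all have charge zero, so they cannot generate $e^{N\alpha}$.

(2) Take $\cV=\cH(n)$ and $G=O(n)$. Weyl's first fundamental theorem gives $\beta=2$. The algebra $\cH(n)^{O(n)}$ is strongly generated by one field in each weight $2,4,6,\dots$, and there is no normally ordered relation among these fields in weight less than $n^2+3n+2$; see \cite{LII} and Section 5 of \cite{LIII}. The generator of weight $n^2+3n$ therefore cannot be omitted.
\end{proof}

\section{A concrete example: $\gg=\gsl_2$ and $G=SL(2)$}

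We conclude with the example treated in \cite{BFH} and at the end of \cite{LIII}, where a strong generating set of weight at most $327$ was found for generic $k$. Let $X^1,X^2,X^3$ be the generators of $V_k(\gsl_2)$ corresponding to an orthonormal basis of $\gsl_2$. Here $d=1$ and $r=3$, and Weyl's theorem for $SO(3)$ gives $\beta=3$. There is no invariant tensor of degree one, and those of degrees two and three are spanned by the bilinear form and the determinant. Their normally ordered polarizations are
$$Q_{ij}=\sum_{a=1}^3{:}\partial^iX^a\,\partial^jX^a{:},\qquad C_{ijl}=\sum_{\pi\in S_3}\sgn(\pi)\,{:}\partial^iX^{\pi(1)}\,\partial^jX^{\pi(2)}\,\partial^lX^{\pi(3)}{:}.$$
By \eqref{defK} we have $K_2=74$ and $K_3=86$, so Theorem \ref{explicit} takes the following form.

\begin{thm} For every $k\neq 0$, including the critical level $k=-2$, the vertex algebra $V_k(\gsl_2)^{SL(2)}$ is strongly generated by
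$$\{Q_{ij}|\ i+j\leq 74\}\cup\{C_{ijl}|\ i+j+l\leq 129\}.$$
In particular, it is strongly generated in weight at most $132$.
\end{thm}

This set is far from minimal. We used nothing about the operator products of $V_k(\gsl_2)$ beyond the nondegeneracy of the double pole, and the same fields strongly generate $\cH(3)^{SO(3)}$.

\end{document}
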